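\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\begin{document}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitions}[theorem]{Definitions}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\A{\mathcal{A}}
\newcommand\K{\mathcal{K}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Ab{\mathrm{Ab}}
\newcommand\Modl[1]{#1\mbox{-}\mathrm{Mod}}
\newcommand\rk{\operatorname{rk}}
\newcommand\im{\operatorname{im}}
\newcommand\col{\operatorname{col}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Rx{R\langle x\rangle}
\newcommand\tri[3]{\left(\begin{smallmatrix}#1&#2\\0&#3\end{smallmatrix}\right)}

\title{Regularity of Sylvester Rank Functions}
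\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Sylvester rank function on an algebra over a field is induced by a homomorphism to a von Neumann regular algebra, answering a question of Jaikin-Zapirain. The regular algebra can be chosen unit-regular, and the ranks may lie in any totally ordered abelian group. We also show that algebras with Sylvester rank functions have the amalgamation property, and we characterize the subrings of unit-regular rings; they include all stably finite regular rings and all stably finite simple rings. The proofs use the abelian category of functors preserving products and directed colimits, on which a rank function becomes additive.
\end{abstract}
\maketitle

\section{Introduction}
A homomorphism from a ring $R$ to a division ring gives every matrix over $R$ a rank. The formal properties of this rank are the axioms for a \emph{Sylvester rank function} (Definitions \ref{RankDef}), and one may ask how much of the homomorphism can be rebuilt from the function. Building on the theory of Cohn \cite{Cohn}, Malcolmson \cite{Mal} showed that every integer-valued Sylvester rank function comes from a division ring. For an algebra $R$ over a field, Schofield \cite[Ch.~7]{Sch} extended this to a bijection
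\begin{equation}\label{Schofield}
\left\{\begin{array}{c}\text{homomorphisms from $R$ to}\\ \text{simple artinian algebras,}\\ \text{up to common extension}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{Sylvester rank functions}\\ \text{on $R$ with values in $\frac1n\Z$}\\ \text{for some $n$}\end{array}\right\}.
\end{equation}

The rank functions that occur in the study of $L^2$-Betti numbers and of sofic approximations take real values (see the survey \cite{Jai}). For them the natural targets are the \emph{von Neumann regular} rings, in which every element $a$ satisfies $aya=a$ for some $y$. A Sylvester rank function is called \emph{regular} if it is induced by a homomorphism to a regular ring equipped with such a function.

\subsection{The regularity problem}
Jaikin-Zapirain \cite[\S5]{Jai} asked whether every Sylvester rank function on an algebra over a field is regular. The answer was known to be positive for the functions in \eqref{Schofield}, and the regular functions are closed under convex combinations and pointwise limits \cite[\S5]{Jai}. The whole space of rank functions has been described for special classes of rings, such as Dedekind domains and skew Laurent polynomial rings over division rings \cite{JL}. As far as we know, the general question has remained open.

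Our main result, Theorem \ref{Main}, answers it positively. The regular algebra that we construct is \emph{unit-regular}, i.e., the element $y$ above can be taken invertible. The ranks are allowed to lie in any totally ordered abelian group, and the group does not have to be enlarged. For rings that are not algebras there is an obstruction, already visible in $\Z/4\Z$. Theorem \ref{AllRings} shows that it is the only one: a Sylvester rank function on an arbitrary ring is regular iff $\rk(p)=\rk(p^2)$ for every prime number $p$.

We also prove, as Theorem \ref{Amalg}, that two algebras with Sylvester rank functions can be amalgamated over any algebra on which the functions agree. Together these results extend \eqref{Schofield} to all real values:
\begin{equation}\label{RealCase}
\left\{\begin{array}{c}\text{homomorphisms from $R$ to regular algebras}\\ \text{with a Sylvester rank function,}\\ \text{up to common extension}\end{array}\right\}
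\longleftrightarrow
\left\{\begin{array}{c}\text{Sylvester rank}\\ \text{functions on $R$}\end{array}\right\}.
\end{equation}

\subsection{Subrings of unit-regular rings}
Cohn's theory yields a criterion, in terms of matrices, for a ring to embed in a division ring. By allowing infinitesimal ranks we obtain such a criterion for embeddings in unit-regular rings (Theorem \ref{Embed}). Recall that a ring is \emph{stably finite} if $XY=I$ implies $YX=I$ for square matrices. Unit-regular rings are stably finite, but a stably finite regular ring need not be unit-regular \cite[Ch.~5]{Goo}. The criterion shows that it always embeds in a unit-regular ring.

We further show that a ring has a homomorphism to a nonzero unit-regular ring iff it has unbounded generating number (Theorem \ref{UGN}). In particular every stably finite simple ring embeds in a simple unit-regular ring. This is an algebraic counterpart of Handelman's theorem \cite{Han} that a stably finite unital $C^*$-algebra maps to a finite $AW^*$-algebra.

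\subsection{The role of interpretation functors}
Our starting point is the duality between definable categories and small exact categories, as developed by Kuber and Rosick\'y \cite{KR}; its additive form goes back to Krause and Prest \cite{Kra,Pre}. It attaches to $\Modl R$ the small abelian category $R^+$ of functors that preserve products and directed colimits. The key fact behind the duality is that every such functor is a quotient of a representable one. This fact turns a rank function, which obeys only inequalities, into an additive function on $R^+$. Moreover every ring homomorphism, flat or not, induces an exact functor between these categories.

We use this in two ways. First, a linear system in a new noncommuting variable $x$ becomes an object of an abelian category, and we define its generic nullity as the supremum of an Euler characteristic over its subobjects. This extends the rank function to $\Rx$ in such a way that $\rk(axa)=\rk(a)$ for all $a\in R$. Second, in a Serre quotient this equality of ranks provides a solution of $aya=a$.

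Several ingredients are known. The passage from rank functions to additive functions is due to Crawley-Boevey \cite{CB} for integer values; see \cite{Li,Vir} for related extensions of real-valued functions. Our presentations of $\Rx$-modules are a form of Higman's linearization, in the spirit of \cite{Ber}. Generic ranks given by extrema over subobjects occur in \cite{FR} and in \cite{Sch}. Schofield's proof of \eqref{Schofield}, which extends a rank function to a coproduct with a matrix algebra, is the closest precursor of Section \ref{Generic}.

Rings and their homomorphisms are unital, modules are left modules unless stated otherwise, and $k$ denotes a field.

\section{Rank functions and interpretation functors}\label{Functors}
In this section $R$ is any ring and $\Gamma$ is a totally ordered abelian group. We give three equivalent descriptions of a rank function and use the last one to enlarge $R$.

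\subsection{Rank functions and dimension functions}
We write $A\oplus B$ for the block diagonal sum of two matrices.

\begin{definitions}\label{RankDef}
A ($\Gamma$-valued) \emph{rank function} on $R$ assigns an element $\rk A\geq0$ of $\Gamma$ to every matrix $A$ over $R$, in such a way that
\begin{itemize}
\item[(R1)] zero matrices have rank $0$, and $u:=\rk(1)>0$;
\item[(R2)] $\rk(AB)\leq\min(\rk A,\rk B)$;
\item[(R3)] $\rk(A\oplus B)=\rk A+\rk B$;
\item[(R4)] $\rk\tri ACB\geq\rk A+\rk B$.
\end{itemize}
It is \emph{faithful} if every nonzero element of $R$ has positive rank. It is a \emph{Sylvester rank function} if $\Gamma=\R$ and $u=1$.

A \emph{dimension function} on $R$ assigns an element $\dim N\geq0$ of $\Gamma$ to every isomorphism class of finitely presented modules. It is required to be additive on direct sums, to satisfy $\dim R>0$, and to satisfy
\begin{equation}\label{DimIneq}
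\dim N_3\leq\dim N_2\leq\dim N_1+\dim N_3
\end{equation}
for every exact sequence $N_1\to N_2\to N_3\to0$.
\end{definitions}

A homomorphism $\varphi:S\to R$ \emph{induces} the rank function $A\mapsto\rk\varphi(A)$ on $S$. If $S$ already carries this function we call $\varphi$ \emph{rank-preserving}. It follows from (R2) and (R3) that $\rk(e+f)=\rk e+\rk f$ for orthogonal idempotents $e,f$, and that $\rk A=\rk(eA)+\rk((1-e)A)$ for a central idempotent $e$.

The next lemma is due to Malcolmson \cite{Mal}. We include the proof since our group of values is arbitrary.

\begin{lemma}\label{RankToDim}
Given a rank function, the formula $\dim(R^n/R^mA)=nu-\rk A$, for $A$ of size $m\times n$, defines a dimension function.
\end{lemma}

\begin{proof}
Two finite presentations of a module are related by adding or deleting a redundant relation, and by adding or deleting a generator together with a relation defining it. Neither operation changes $nu-\rk A$. Nonnegativity and additivity follow from (R2) and (R3).

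Consider an exact sequence $N_1\to N_2\to N_3\to0$. Let $N_1$ and $N_2$ be presented by $A$ and $B$, where $A$ has $n$ columns. The first map is given by a matrix $F$ with $AF=GB$ for some $G$, and $N_3$ is presented by $\binom FB$. The first inequality in \eqref{DimIneq} follows from (R2). For the second we use
\[
\begin{pmatrix}A&-G\\I&0\\0&I\end{pmatrix}\begin{pmatrix}I&F\\0&B\end{pmatrix}=\begin{pmatrix}A&0\\I&F\\0&B\end{pmatrix}.
\]
The left side has rank at most $nu+\rk B$. By (R4) the right side has rank at least $\rk A+\rk\binom FB$.
\end{proof}

\subsection{Length functions}
Let $R^+:=[\Modl R,\Ab]^{\prod\to}$ be the category of additive functors that preserve products and directed colimits. For a finitely presented module $N$, the functor $h_N:=\Hom_R(N,-)$ belongs to $R^+$, and it is projective by the Yoneda lemma. We denote the forgetful functor $h_R$ by $U_R$, or simply by $U$. An $m\times n$ matrix $A$ acts on columns as a morphism $U^n\to U^m$, whose kernel is $h_N$ for $N=R^n/R^mA$.

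\begin{theorem}[{\cite[Propositions~4.1.2, 4.3.3]{KR}; see also \cite{Kra,Pre}}]\label{Cover}
The category $R^+$ is abelian and skeletally small, with kernels and cokernels computed pointwise. Every object is a quotient of $h_N$ for some finitely presented module $N$.
\end{theorem}

For example, $k^+$ is equivalent to the category of finite-dimensional vector spaces, with simple object $U_k$. For a homomorphism $\varphi:S\to R$, precomposition with restriction of scalars is an exact functor $\varphi^+:S^+\to R^+$. It sends $U_S$ to $U_R$, and a matrix $A$ to $\varphi(A)$.

\begin{definition}
A \emph{length function} on $R^+$ assigns an element $\ell(X)\geq0$ of $\Gamma$ to every object, is additive on short exact sequences, and satisfies $\ell(U)>0$.
\end{definition}

\begin{pro}[cf.~\cite{CB}]\label{Three}
Rank functions on $R$, dimension functions on $R$ and length functions on $R^+$ correspond bijectively by the formulas
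\[
\rk A=\ell(\im A),\qquad\dim N=\ell(h_N).
\]
The rank function induced by $\varphi:S\to R$ corresponds to $\ell\circ\varphi^+$.
\end{pro}

\begin{proof}
Let $\dim$ be a dimension function and let $X\in R^+$. Applying Theorem \ref{Cover} twice, we write $X$ as the cokernel of a morphism $h_{N_2}\to h_{N_1}$. This morphism is induced by a homomorphism $N_1\to N_2$, with cokernel $N_3$ say, and we get a projective resolution
\[
0\to h_{N_3}\to h_{N_2}\to h_{N_1}\to X\to0.
\]
Put $\ell(X):=\dim N_1-\dim N_2+\dim N_3$, which is nonnegative by \eqref{DimIneq}. Schanuel's lemma and the Yoneda lemma show that $\ell(X)$ does not depend on the resolution, and the horseshoe lemma shows that $\ell$ is additive. Clearly $\ell$ is the only length function with $\ell(h_N)=\dim N$.

Given a length function, $\rk A:=\ell(\im A)$ satisfies (R1)--(R3). It satisfies (R4) because the image of $\tri ACB$ maps onto $\im B$ with kernel containing $\im A$. Since $\ell(\ker A)+\ell(\im A)=n\,\ell(U)$, these two constructions and that of Lemma \ref{RankToDim} compose to the identity, wherever we start. The last assertion follows from the exactness of $\varphi^+$.
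\end{proof}

\subsection{The closure of a ring with a rank function}
Fix a rank function on $R$. The objects of length $0$ form a Serre subcategory of $R^+$; let $\A$ be the quotient. The function $\ell$ descends to an additive function on $\A$ which is positive on all nonzero objects.

\begin{definition}
The \emph{closure} of $R$ is the ring $\overline R:=\End_\A(U)$, with the rank function $\rk A:=\ell(\im A)$.
\end{definition}

The axioms hold for the same reasons as in Proposition \ref{Three}. This rank function is faithful, and the natural homomorphism $R\to\overline R$ is rank-preserving. If $R$ is a $k$-algebra, then $R^+$ and $\A$ are $k$-linear, so $R\to\overline R$ is a homomorphism of $k$-algebras.

\begin{lemma}\label{Closure}
Let $a,x\in\overline R$.
\begin{enumerate}
\item If $\rk a=u$, then $a$ is invertible.
\item If $\rk(axa)=\rk a$, then $aya=a$ for some $y\in\overline R$.
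\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that an endomorphism of $X\in\A$ has image of length $\ell(X)$. Then its kernel and cokernel have length $0$, so it is invertible. This gives (1).

For (2), factor $a=\iota\pi$ with $\pi:U\to X$ epic and $\iota:X\to U$ monic. Put $\theta:=\pi x\iota$. Since $axa=\iota\theta\pi$, the image of $\theta$ has length $\rk a=\ell(X)$, so $\theta$ is invertible. The element $y:=x\iota\theta^{-2}\pi x$ satisfies $\pi y\iota=1_X$, whence $aya=a$.
\end{proof}

\section{Adjoining a generic element}\label{Generic}
Let $R$ be a $k$-algebra and let $\Rx$ be the coproduct of $R$ and $k[x]$ in the category of $k$-algebras. An $\Rx$-module is thus an $R$-module with a $k$-linear endomorphism $x$. In this section we extend rank functions from $R$ to $\Rx$.

\subsection{Presentations}
We first describe finitely presented $\Rx$-modules by data over $R$ and $k$.

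\begin{definitions}
A \emph{presentation} $p=(Y,W,\alpha,\beta)$ consists of a finitely presented $R$-module $Y$, a finite-dimensional $k$-space $W$, and $k$-linear maps $\alpha,\beta:W\to Y$. It is \emph{reduced} if $\alpha$ is injective.

A \emph{morphism} $p\to p'$ consists of an $R$-linear map $Y\to Y'$ and a $k$-linear map $W\to W'$ compatible with $\alpha,\alpha'$ and with $\beta,\beta'$.
\end{definitions}

Direct sums and cokernels of presentations are formed componentwise. Let $N(p)$ be the quotient of $\Rx\otimes_RY$ by the relations $x\otimes\alpha w=1\otimes\beta w$, for $w\in W$. It is a finitely presented module with the universal property
\[
\Hom_{\Rx}(N(p),X)=\{f\in\Hom_R(Y,X):xf\alpha=f\beta\}.
\]
Hence the functor $N$ preserves direct sums and cokernels.

Let $q:=(R,k,0,\eta)$, where $\eta:k\to R$ is the structure map. We consider two \emph{moves} on a presentation $p$.
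\begin{itemize}
\item (Expansion) For $y\in Y$, let $p[y]$ have components $Y\oplus R$ and $W\oplus k$, where $\alpha$ and $\beta$ are extended by $\alpha(0,1)=(y,0)$ and $\beta(0,1)=(0,1)$. The inclusion $p\to p[y]$ splits in each component and has cokernel $q$.
\item (Contraction) For $0\neq w\in\ker\alpha$, let $p/w$ have components $Y/R\beta w$ and $W/kw$. It is the cokernel of the morphism $q\to p$ that sends $1\in R$ to $\beta w$ and $1\in k$ to $w$.
\end{itemize}
By the universal property, the morphisms $p\to p[y]$ and $p\to p/w$ induce isomorphisms under $N$. We treat these isomorphisms as identifications.

\begin{lemma}\label{Present}
\begin{enumerate}
\item Every presentation becomes reduced after finitely many contractions. If $p$ is reduced, then $Y\to N(p)$ is injective.
\item Every homomorphism $f:N(p')\to N(p)$ is induced by a morphism $p'\to\tilde p$, where $\tilde p$ is obtained from $p$ by finitely many moves.
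\item Every finitely presented $\Rx$-module is isomorphic to some $N(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A contraction lowers $\dim_kW$. Suppose that $p$ is reduced. As $k$ is a field, the map $\beta\alpha^{-1}:\alpha W\to Y$ extends to a $k$-linear endomorphism of $Y$. This makes $Y$ an $\Rx$-module, and the identity of $Y$ factors through $N(p)$.

(2) By (1) we may assume that $p$ is reduced and that $W\subseteq Y\subseteq N(p)$. Then $\alpha$ is the inclusion and $\beta$ is the restriction of $x$. If $y\in Y\setminus W$, then $p[y]$ is reduced, and its components are the subsets $Y+Rxy$ and $W+ky$ of $N(p)$. So any element $y$ of $Y$ can be put into $W$, after which $xy$ lies in $Y$. Since $Y$ generates $N(p)$, finitely many such expansions put any given finite subset of $N(p)$ into $W$.

We apply this to the images under $f$ of finite generating sets of $Y'$ and of $\alpha'W'$. Then $f$ gives an $R$-linear map $Y'\to Y$, and $f\alpha'$ gives a $k$-linear map $W'\to W$. These form a morphism because $xf\alpha'=f\beta'$, and this morphism induces $f$.

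(3) The free module $\Rx^n$ is $N(R^n,0,0,0)$. Apply (2) to a homomorphism between free modules and take the cokernel.
\end{proof}

\subsection{Generic nullity}
Fix a $\Gamma$-valued rank function on $R$, with length function $\ell$, and two homomorphisms of $k$-algebras $\varphi,\psi:S\to R$. We assume that
\begin{equation}\label{Hyp}
\Gamma=\R\qquad\text{or}\qquad S=k.
\end{equation}

Let $\K$ be the category of quadruples $c=(P,V,\sigma,\tau)$, where $P\in R^+$, $V\in S^+$, and
\[
\sigma:P\to\varphi^+V,\qquad\tau:P\to\psi^+V
\]
are morphisms in $R^+$. A morphism of $\K$ is a pair of morphisms compatible with these data. Since $\varphi^+$ and $\psi^+$ are exact, $\K$ is abelian and exactness can be checked componentwise. We define
\[
\chi(c):=\ell(P)-\ell(\psi^+V),\qquad\nu(c):=\sup\{\chi(c'):c'\subseteq c\}.
\]
The function $\chi$ is additive on short exact sequences. One may think of $c$ as the linear system $x\sigma=\tau$, with $\ell(P)$ unknowns and $\ell(\psi^+V)$ equations. Each subobject forces a space of solutions of size at least its $\chi$, and $\nu(c)$ is the best bound obtained in this way.

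\begin{lemma}
The supremum $\nu(c)$ exists in $\Gamma$, and $0\leq\nu(c)\leq\ell(P)$. If $S=k$, it is attained.
\end{lemma}

\begin{proof}
The bounds are clear, and they settle the case $\Gamma=\R$. Let $S=k$, so that $V$ has a finite composition series. For $V_1\subseteq V$, the largest subobject of $c$ with second component $V_1$ has first component $\sigma^{-1}(\varphi^+V_1)\cap\tau^{-1}(\psi^+V_1)$. Let $f(V_1)$ be the value of $\chi$ on this subobject. It suffices to show that $f$ has a maximum. Taking the intersection and the sum of two such subobjects, we get
\[
f(V_1)+f(V_2)\leq f(V_1\cap V_2)+f(V_1+V_2).
\]

Call $V_1$ \emph{good} if $f(V')\leq f(V_1)$ for all $V'\subseteq V_1$. The zero object is good, so there is a maximal good subobject $V_0$. The inequality above gives $f(V')\leq f(V'+V_0)$ for every $V'\subseteq V$. Therefore, if $f(V_0)$ is not the maximum, there is a minimal $V_1\supseteq V_0$ with $f(V_1)>f(V_0)$. For $V'\subseteq V_1$, minimality gives $f(V')\leq f(V'+V_0)\leq f(V_1)$. Thus $V_1$ is good, which contradicts the choice of $V_0$.
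\end{proof}

\begin{lemma}\label{Nullity}
\begin{enumerate}
\item If $0\to c_1\to c_2\to c_3$ is exact, then $\nu(c_1)\leq\nu(c_2)\leq\nu(c_1)+\nu(c_3)$.
\item $\nu(c\oplus c')=\nu(c)+\nu(c')$.
\item If $0\to c_1\to c_2\to c_3\to0$ is exact and $\chi(c_1)=\nu(c_1)=0$, then $\nu(c_2)=\nu(c_3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subobject of $c_2$ is an extension of a subobject of $c_3$ by a subobject of $c_1$, which gives (1). The inequalities $\leq$ in (2) and (3) follow from (1). For the reverse inequality in (2), take direct sums of subobjects. In (3), a subobject of $c_3$ and its preimage in $c_2$ have the same value of $\chi$.
\end{proof}

Let $p=(Y,W,\alpha,\beta)$ be a presentation. Both $\varphi^+$ and $\psi^+$ send $\Hom_k(W,U_S)$ to $\Hom_k(W,U_R)$, so we have an object
\[
c(p):=(h_Y,\ \Hom_k(W,U_S),\ -\circ\alpha,\ -\circ\beta)
\]
of $\K$. The contravariant functor $c$ preserves direct sums and takes cokernels to kernels. We write $\nu(p)$ for $\nu(c(p))$. By Lemma \ref{Nullity}(1), if $p_3$ is the cokernel of a morphism $p_1\to p_2$, then
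\begin{equation}\label{NuIneq}
\nu(p_3)\leq\nu(p_2)\leq\nu(p_1)+\nu(p_3).
\end{equation}

\begin{lemma}\label{Moves}
Moves do not change $\nu(p)$. If $N(p)=0$, then $\nu(p)=0$.
\end{lemma}

\begin{proof}
We have $c(q)=(U_R,U_S,0,\mathrm{id})$, so $\chi(c(q))=0$. A subobject of $c(q)$ with components $P_1,V_1$ satisfies $P_1\subseteq\psi^+V_1$, so $\nu(q)=0$. Invariance under contractions now follows from \eqref{NuIneq}. For an expansion, apply Lemma \ref{Nullity}(3) to the exact sequence
\[
0\to c(q)\to c(p[y])\to c(p)\to0.
\]
If $N(p)=0$, we may contract $p$ until it is reduced. Then $Y=0$ by Lemma \ref{Present}(1), and so $\nu(p)=0$.
\end{proof}

\subsection{The extension theorem}
We now show that $\nu(p)$ is the dimension of $N(p)$ for a rank function on $\Rx$.

\begin{theorem}\label{Extension}
Let $R$ be a $k$-algebra with a $\Gamma$-valued rank function, and let $\varphi,\psi:S\to R$ be homomorphisms of $k$-algebras. Assume \eqref{Hyp}. Then the rank function extends to a $\Gamma$-valued rank function on $\Rx$ with the following properties.
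\begin{enumerate}
\item $\rk(x\varphi(s)-\psi(s)x)=0$ for all $s\in S$.
\item If $\varphi$ and $\psi$ induce the same rank function on $S$, then $\rk x=u$.
\item If $S=k$, then $\rk(axb)=\min(\rk a,\rk b)$ for all $a,b\in R$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider a homomorphism $f:N(p_1)\to N(p_2)$. By Lemmas \ref{Present}(2) and \ref{Moves} we may assume, without changing $\nu(p_2)$, that $f$ is induced by a morphism $p_1\to p_2$. The cokernel $p_3$ of this morphism satisfies \eqref{NuIneq}, and $N(p_3)$ is the cokernel of $f$.

If $f$ is surjective, then $\nu(p_3)=0$ by Lemma \ref{Moves}, and so $\nu(p_2)\leq\nu(p_1)$. Applying this to an isomorphism and to its inverse, we see that
\[
\dim N(p):=\nu(p)
\]
depends only on the isomorphism class of $N(p)$. By Lemma \ref{Present}(3) this defines $\dim$ on all finitely presented $\Rx$-modules. It is additive by Lemma \ref{Nullity}(2), and \eqref{NuIneq} for an arbitrary $f$ is \eqref{DimIneq}. Taking $W=0$ gives $\dim(\Rx\otimes_RY)=\ell(h_Y)=\dim Y$. So we have a dimension function, and by Proposition \ref{Three} a rank function on $\Rx$ that extends the given one.

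To compute the rank of an element $z$, we use $\dim(\Rx/\Rx z)=u-\rk z$.

(1) Let $z=x\varphi(s)-\psi(s)x$. Then $\Rx/\Rx z\cong N(p)$, where $Y$ is free on generators $g,h$, the space $W$ is $k^2$, and $\alpha$ and $\beta$ send its basis to $(g,\varphi(s)g)$ and $(h,\psi(s)h)$ respectively. Let $V_1\subseteq U_S^2$ be the graph of $s$. Then $\varphi^+V_1$ is the graph of $\varphi(s)$ and contains $\im\sigma$. Likewise $\psi^+V_1$ is the graph of $\psi(s)$ and contains $\im\tau$. So $c(p)$ has a subobject with components $U_R^2$ and $V_1$, on which $\chi$ equals $2u-u$. Hence $\nu(p)\geq u$ and $\rk z=0$.

(2) We have $\Rx/\Rx x\cong N(p)$ for $p=(R,k,\eta,0)$, and $c(p)=(U_R,U_S,\mathrm{id},0)$. A subobject with components $P_1,V_1$ satisfies $P_1\subseteq\varphi^+V_1$. Hence its $\chi$ is at most $\ell(\varphi^+V_1)-\ell(\psi^+V_1)$, which is $0$ by Proposition \ref{Three}. Thus $\nu(p)=0$.

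(3) Let $z=axb$. Then $\Rx/\Rx z\cong N(p)$, where
\[
Y=R\oplus R/Ra,\qquad W=k,\qquad\alpha(1)=(b,0),\qquad\beta(1)=(0,1+Ra).
\]
The components of $c(p)$ are $U_R\oplus\ker a$ and the simple object $U_k$. Consider a subobject with components $P_1,V_1$. If $V_1=0$, then $P_1\subseteq\ker\sigma\cap\ker\tau=\ker b\oplus0$, so $\chi\leq u-\rk b$. If $V_1=U_k$, then $\chi\leq u+(u-\rk a)-u$. Therefore $\rk z\geq\min(\rk a,\rk b)$. The reverse inequality is (R2).
\end{proof}

\section{Regular envelopes}
We obtain regular rings by alternating the extension theorem with the closure construction.

\subsection{Algebras over a field}
We use the following criterion \cite[Theorem~4.1]{Goo}: a regular ring $E$ is unit-regular iff, for all idempotents $e,f\in E$, an isomorphism $eE\cong fE$ of right modules implies $(1-e)E\cong(1-f)E$.

\begin{theorem}\label{Main}
Let $R$ be a $k$-algebra with a $\Gamma$-valued rank function. There are a unit-regular $k$-algebra $E$ with a faithful $\Gamma$-valued rank function and a rank-preserving homomorphism of $k$-algebras $R\to E$. Moreover, for idempotents $e,f\in E$ with $\rk e\leq\rk f$, the module $eE$ is isomorphic to a direct summand of $fE$.

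In particular, every Sylvester rank function on an algebra over a field is regular.
\end{theorem}

\begin{proof}
Put $R_0:=R$. Given $R_n$, extend its rank function to $R_n\langle x\rangle$ by Theorem \ref{Extension} with $S=k$, and let $R_{n+1}$ be the closure of $R_n\langle x\rangle$. Let $E$ be the colimit of the rank-preserving homomorphisms $R_n\to R_{n+1}$. It inherits a rank function, which is faithful because it is faithful on $R_n$ for all $n\geq1$.

By Theorem \ref{Extension}(3), for all $a,b\in R_n$ there is $x\in R_{n+1}$ with $\rk(axb)=\min(\rk a,\rk b)$. Taking $b=a$ and applying Lemma \ref{Closure}(2), we find that $E$ is regular.

Let $e,f\in E$ be idempotents with $\rk e\leq\rk f$. Choose $x$ such that $d:=fxe$ has rank $\rk e$. Choose $y$ with $dyd=d$, and put $v:=eyf$. Then $dvd=d$, so $vd\in eEe$ and $dv\in fEf$ are idempotents of rank $\rk d=\rk e$. The idempotent $e-vd$ has rank $0$, and hence $vd=e$. Thus $eE$ is isomorphic to the direct summand $dvE$ of $fE$. If $\rk e=\rk f$, the same argument gives $dv=f$, so that $eE\cong fE$.

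Conversely, if $eE\cong fE$, then $e\in EfE$ and $f\in EeE$ are witnessed by single products $e=afb$ and $f=bea$, and so $\rk e=\rk f$. Then $\rk(1-e)=\rk(1-f)$, and by the previous paragraph $(1-e)E\cong(1-f)E$. Hence $E$ is unit-regular.
\end{proof}

\begin{rmk}
If $\Gamma=\Z$, then $E$ has no infinite family of nonzero orthogonal idempotents, so it is semisimple. Any two of its minimal right ideals are comparable, so it is simple artinian, and it is a division ring when $u=1$. Thus Theorem \ref{Main} contains the existence part of \eqref{Schofield}.
\end{rmk}

\subsection{Arbitrary rings}
On $\Z/4\Z$, half the composition length is a dimension function, for which $\rk(2)=\frac12$ and $\rk(4)=0$. It is not regular, because in a regular ring a prime number $p$ is central and therefore a multiple of $p^2$. We show that primes are the only source of such examples.

\begin{lemma}\label{Primes}
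Let $E$ be a ring in which $p\in p^2E$ for every prime number $p$. There are pairwise orthogonal central idempotents $e_p\in E$ such that $pe_p=0$ and $p$ is invertible in $(1-e_p)E$.
\end{lemma}

\begin{proof}
If $p=p^2y$, then $E$ is the direct sum of the two-sided ideals $pE$ and $\{r:pr=0\}$, and multiplication by $p$ is bijective on the first. Let $e_p$ be the identity of the second. For distinct primes $p,p'$ the element $e_pe_{p'}$ is annihilated by both, so it is zero.
\end{proof}

In this situation we write $f_n:=1-\sum_{p\leq n}e_p$.

\begin{theorem}\label{AllRings}
A Sylvester rank function on a ring $R$ is regular iff $\rk(p)=\rk(p^2)$ for every prime number $p$. In that case it is induced by a homomorphism to a unit-regular ring.
\end{theorem}

\begin{proof}
Necessity was observed above. For sufficiency we replace $R$ by $\overline R$. Lemma \ref{Closure}(2), with $a=p$ and $x=1$, shows that Lemma \ref{Primes} applies. Put
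\[
\rk_pA:=\rk(e_pA),\qquad\rk_0A:=\lim_{n\to\infty}\rk(f_nA),
\]
where the limit exists because the sequence is nonincreasing. Then $\rk=\rk_0+\sum_p\rk_p$, and each summand is either zero or a real-valued rank function. We discard those that are zero.

Since $\rk_p(p)=0$, the closure of $R$ for $\rk_p$ is an algebra over $\Z/p\Z$. Since $\rk_0(p)=\rk_0(1)$ for all $p$, the closure for $\rk_0$ is an algebra over $\Q$ by Lemma \ref{Closure}(1). Theorem \ref{Main} now shows that each summand is induced by a homomorphism to a unit-regular ring. The product of these rings is unit-regular. The sum of their rank functions is a Sylvester rank function on the product, and it induces $\rk$.
\end{proof}

\subsection{Amalgamation}
So far we have used Theorem \ref{Extension} only with $S=k$. The general case shows that homomorphisms with the same ranks become conjugate in an extension.

\begin{pro}\label{Conj}
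Let $R$ be a $k$-algebra with a real-valued rank function, and let $\varphi,\psi:S\to R$ be homomorphisms of $k$-algebras that induce the same rank function on $S$. There are a rank-preserving homomorphism of $k$-algebras $R\to T$ and a unit $t\in T$ such that $t\varphi(s)=\psi(s)t$ holds in $T$ for all $s\in S$.
\end{pro}

\begin{proof}
Let $T$ be the closure of $\Rx$ for the rank function of Theorem \ref{Extension}, and let $t$ be the image of $x$. Elements of rank $0$ vanish in $T$, and elements of rank $u$ are invertible.
\end{proof}

\begin{theorem}\label{Amalg}
Let $R_1,R_2$ be $k$-algebras with Sylvester rank functions, and let $\varphi_i:S\to R_i$ be homomorphisms of $k$-algebras that induce the same rank function on $S$. There are a unit-regular $k$-algebra $E$ with a faithful Sylvester rank function and rank-preserving homomorphisms $g_i:R_i\to E$ such that $g_1\varphi_1=g_2\varphi_2$.
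\end{theorem}

\begin{proof}
Give $R:=R_1\times R_2$ the sum of the two rank functions, so that $u=2$. The homomorphisms $\varphi,\psi:S\times S\to R$ defined by
\[
\varphi(s,s'):=(\varphi_1s,\varphi_2s'),\qquad\psi(s,s'):=(\varphi_1s',\varphi_2s)
\]
induce the same rank function. Take $T$ and $t$ from Proposition \ref{Conj}, and let $e\in T$ be the image of $(1,0)$. Then $\rk e=1$, so the rank function of $T$ restricts to a Sylvester rank function on $eTe$.

We have $t^{-1}(0,1)t=t^{-1}\psi(1,0)t=e$. Hence $g_1(r):=(r,0)$ and $g_2(r):=t^{-1}(0,r)t$ define rank-preserving homomorphisms from $R_1$ and $R_2$ to $eTe$. They satisfy
\[
g_2\varphi_2(s)=t^{-1}\psi(s,0)t=\varphi(s,0)=g_1\varphi_1(s).
\]
It remains to apply Theorem \ref{Main} to $eTe$.
\end{proof}

We say that $\varphi_1$ and $\varphi_2$ \emph{have a common extension} when the conclusion of this theorem holds. It clearly forces them to induce the same rank function, so Theorems \ref{Main} and \ref{Amalg} give the following.

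\begin{cor}
For every $k$-algebra $R$, taking the induced rank function gives the bijection \eqref{RealCase}.
\end{cor}

\section{Subrings of unit-regular rings}
An element may have rank $0$ for every Sylvester rank function and still survive in a unit-regular ring. This section therefore needs Theorem \ref{Main} for nonarchimedean groups $\Gamma$.

\subsection{An embedding criterion}
Let $\lesssim$ be the smallest preorder on the matrices over a ring $R$ such that
\[
XAY\lesssim A\qquad\text{and}\qquad A\oplus B\lesssim\tri ACB
\]
whenever the sizes match. This is the preorder underlying the Malcolmson semigroup of \cite{HL}. Both generating relations persist when the same diagonal block is added to each side. So the classes of mutually comparable matrices form a partially ordered commutative monoid under $\oplus$. Its least element and identity is the class of the zero matrices.

\begin{definition}
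An element $a\in R$ is \emph{negligible} if $(a)\oplus D\lesssim D$ for some matrix $D$ over $R$.
\end{definition}

Ring homomorphisms send negligible elements to negligible elements.

\begin{lemma}\label{Separate}
If $a\in R$ is not negligible, then there is a rank function on $R$, with values in some totally ordered abelian group, such that $\rk a>0$.
\end{lemma}

\begin{proof}
Let $G$ be the group completion of the monoid above, and let $G_+$ be the submonoid $\{[A]-[B]:B\lesssim A\}$. It contains $[A]$ for every $A$. The hypothesis says that $-[a]\notin G_+$. Then $-n[a]\notin G_+$ for all $n\geq1$, since otherwise we could add $(n-1)[a]$. Therefore $-[a]$ is not in the convex cone generated by $G_+$ in $G\otimes\Q$.

By Zorn's lemma this cone lies in a convex cone $C$ that is maximal subject to $-[a]\notin C$. Suppose that neither $v$ nor $-v$ lies in $C$. Then $-[a]=c+\lambda v=c'-\mu v$ with $c,c'\in C$ and $\lambda,\mu>0$, and so $-(\lambda+\mu)[a]=\mu c+\lambda c'\in C$, a contradiction. Hence $C$ defines a total order on $\Gamma:=(G\otimes\Q)/(C\cap-C)$.

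Let $\rk A$ be the image of $[A]$ in $\Gamma$. Then $\rk(1)\geq\rk a>0$, and the remaining axioms hold by construction.
\end{proof}

\begin{lemma}\label{NoNegl}
A stably finite regular ring $E$ has no nonzero negligible element.
\end{lemma}

\begin{proof}
Let $\col A$ be the right $E$-module spanned by the columns of $A$. Over a regular ring, every finitely generated submodule of a projective module is a direct summand \cite[Theorem~1.11]{Goo}. Now $\col(XAY)$ is a quotient of $\col(AY)\subseteq\col A$, and $\col\tri ACB$ maps onto $\col B$ with kernel containing $\col A$. It follows that whenever $A\lesssim B$, the module $\col A$ is isomorphic to a direct summand of $\col B$.

So if $a$ is negligible, there is a finitely generated projective module $P$ with $P\cong P\oplus aE\oplus P'$ for some $P'$. Adding a complement of $P$, we may take $P$ to be free. Stable finiteness then gives $aE=0$.
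\end{proof}

\begin{theorem}\label{Embed}
The following are equivalent for a ring $R$.
\begin{enumerate}
\item $R$ embeds in a unit-regular ring.
\item $R$ embeds in a stably finite regular ring.
\item For every nonzero $a\in R$ there is a prime field $F$ such that $a\otimes1$ is not negligible in $R\otimes_\Z F$.
\end{enumerate}
If $R$ is an algebra over a field, then (3) says that $0$ is the only negligible element of $R$.
\end{theorem}

\begin{proof}
Unit-regular rings are stably finite \cite[Ch.~5]{Goo}, so (1) implies (2).

Assume (2), say $R\subseteq E$, and apply Lemma \ref{Primes} to $E$. The ring $E\otimes\Z/p\Z$ is the direct factor $e_pE$, and $E\otimes\Q$ is the directed colimit of the direct factors $f_nE$. So all the rings $E\otimes F$ are stably finite and regular. Suppose that $a$ vanishes in all of them. Then $f_na=0$ for some $n$ and $e_pa=0$ for all $p$, so $a=0$. Hence a nonzero $a\in R$ remains nonzero in some $E\otimes F$. By Lemma \ref{NoNegl} it is not negligible there, and so it is not negligible in $R\otimes F$.

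Assume (3) and let $a\neq0$. Lemma \ref{Separate} and Theorem \ref{Main}, applied to the $F$-algebra $R\otimes F$, give a homomorphism from $R$ to a unit-regular ring in which $a$ has positive rank. The product of these homomorphisms, over all $a\neq0$, is an embedding in a unit-regular ring.

Finally, if $R$ is an algebra over a field, then $R\otimes F$ is $R$ for the prime subfield and is zero for every other $F$.
\end{proof}

\begin{cor}
Every stably finite regular ring embeds in a unit-regular ring.
\end{cor}

\subsection{Unbounded generating number}
A ring has \emph{unbounded generating number} if there is no factorization $I_{n+1}=XY$ in which $X$ has $n$ columns. Nonzero stably finite rings have this property, as one sees by padding $X$ and $Y$ with zeros.

The next lemma shows that such a ring has a rank function. We do not claim this fact as new; we recall it being attributed to F.~M.~Schneider (cf.~\cite{HL}). We give a proof for completeness.

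\begin{lemma}\label{Laurent}
If $R$ has unbounded generating number, then $1\in R$ is not negligible.
\end{lemma}

\begin{proof}
First, the Laurent series ring $R((t))$ has unbounded generating number. Otherwise $t^dI_{n+1}=XY$ over $R[[t]]$ for some $d$, where $X$ has $n$ columns. Reduce modulo $t^m$ and regard the matrices as maps between free right $R$-modules. Then the identity matrix of size $(m-d)(n+1)$ factors through $R^{mn}$, which is impossible for large $m$.

Say that $I_j$ \emph{divides} $A$ if $I_j=XAY$ over some iterated Laurent series ring $R((t_1))\cdots((t_r))$. We claim that this property passes from $A$ to $A'$ whenever $A\lesssim A'$. This is clear for the first generating relation. For the second, let $I_j=X(A\oplus B)Y$ over a ring $T$. Over $T((t))$, the matrix $\tri A{tC}B$ is obtained from $\tri ACB$ by multiplying on both sides by invertible diagonal matrices. Moreover $X\tri A{tC}BY$ has the form $I_j+tZ$ with $Z$ over $T$, so it is invertible. This proves the claim.

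Now suppose that $(1)\oplus D\lesssim D$, where $D$ has $n$ columns. Iterating, we get $I_{n+1}\lesssim I_{n+1}\oplus D\lesssim D\lesssim I_n$. So $I_{n+1}$ divides $I_n$, which contradicts the first paragraph.
\end{proof}

\begin{theorem}\label{UGN}
A ring has a homomorphism to a nonzero unit-regular ring iff it has unbounded generating number.
\end{theorem}

\begin{proof}
A factorization $I_{n+1}=XY$ is preserved by homomorphisms, so the condition is necessary. Conversely, if it holds for $R$, then Lemmas \ref{Laurent} and \ref{Separate} give a rank function on $R$.

Suppose that $\rk(p)<u$ for some prime number $p$. Then $\dim(R/pR)>0$, and the dimension function of $R$ restricts to a dimension function on $R/pR$. If there is no such prime, then $\overline R$ is a $\Q$-algebra by Lemma \ref{Closure}(1). In both cases $R$ maps to an algebra over a field that carries a rank function, and Theorem \ref{Main} applies.
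\end{proof}

Quotients of unit-regular rings are unit-regular, so we may divide the target by a maximal ideal.

\begin{cor}
A simple ring embeds in a simple unit-regular ring iff it is stably finite.
\end{cor}

\section{Future directions}
Theorem \ref{Main} holds for every totally ordered group of values, whereas our proof of Theorem \ref{Amalg} uses the completeness of $\R$ to form $\nu$. We do not know whether amalgamation holds for nonarchimedean rank functions.

The two cases \eqref{Schofield} and \eqref{RealCase} suggest an approximation problem. Is every Sylvester rank function on a free algebra a pointwise limit of functions induced by simple artinian algebras? Our construction never leaves the group of values with which it starts, and so it gives no information about this.

Finally, the universal additive invariant of $R^+$ takes its values in a monoid that need not be cancellative. It would be interesting to know whether one can adjoin a solution of $aya=a$ without creating new inequalities in this monoid. Generic elements are not suitable for that purpose, since they make any two principal right ideals comparable.

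\end{document}
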